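\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.2cm,vmargin=2.7cm]{geometry}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Chern numbers of random matrix fields]{Universal variance and slow decorrelation of Chern numbers of random matrix fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chern number, random matrix field, Wiener chaos, Dyson Brownian motion, hyperuniformity}
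\subjclass[2020]{60B20, 60G15, 60G60, 81Q70}

\begin{document}

\begin{abstract}
We study the Chern numbers of the eigenvector bundles of a smooth Gaussian field of $N\times N$ Hermitian matrices over a closed surface. In 1995, Walker and Wilkinson predicted that, in the bulk of the spectrum and for large $N$, their variance equals a universal constant times the area of the surface times the squared density of states. We prove this law, for each individual band and gap, and for general smooth covariance kernels.

It was also conjectured that the Chern numbers of different gaps are uncorrelated. We disprove this: their limiting covariances are not summable, and their Ces\`aro sums grow logarithmically, in agreement with recent simulations. As an application, the net charge of the level crossings in a three-dimensional domain obeys a surface law with a universal coefficient.

The proofs rest on an exact chaos expansion of the Chern number, which turns its variance into a variational problem for the eigenvalues of a single GUE matrix.
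\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Random matrix fields and their Chern numbers}
Let $M$ be a closed oriented surface and let $\HH$ be the space of $N\times N$ Hermitian matrices. We consider a centered Gaussian field $H\colon M\to\HH$ with covariance
\begin{equation}\label{eq_cov}
\E\big[\tr(AH(x))\,\tr(BH(y))\big]=\kappa(x,y)\,\tr(AB),\qquad A,B\in\HH,
\end{equation}
where $\kappa$ is a real positive semi-definite kernel that does not depend on $N$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$. Under the assumptions below, almost surely they are simple at every point of $M$ (Lemma \ref{lem_trans}). The projection $\Pi_n$ onto the first $n$ eigenvectors then defines a vector bundle over $M$. Its Chern number
\begin{equation}\label{eq_G}
G_n=\frac{i}{2\pi}\int_M \tr\big(\Pi_n\,d\Pi_n\wedge d\Pi_n\big)\in\Z
\end{equation}
is called the \emph{Chern number of the $n$th gap}. The \emph{Chern number of the $n$th band}, that is, of the $n$th eigenline, is $\mathrm{Ch}_n=G_n-G_{n-1}$.

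When $M$ is a Brillouin zone and $H$ is a Bloch Hamiltonian, $G_n$ is the quantized Hall conductance \cite{TKNN,Simon}. The field \eqref{eq_cov} is the random matrix model for these integers in chaotic and disordered systems \cite{WW,GW,SWG}.

\subsection{Assumptions}\label{sec_ass}
We assume the following.
\begin{itemize}
\item The kernel $\kappa$ is $C^\infty$ and $\kappa(x,x)=1$. Thus $H$ has smooth paths, each $H(x)$ is a GUE matrix, and $dH(x)$ is independent of $H(x)$.
\item The tensor $g=d_xd_y\kappa|_{x=y}$ is a Riemannian metric. It is the covariance of the level velocity $d\lambda_n$. We write $|M|$ for the corresponding area.
\item $|\kappa(x,y)|<1$ whenever $x\neq y$.
\end{itemize}
For example, one can take $H(x)=\sum_i\varphi_i(x)A_i$, where the $A_i$ are independent GUE matrices and $\varphi$ embeds $M$ in a unit sphere without antipodal pairs.

We fix $\varepsilon\in(0,1/2)$ and call $n$ a \emph{bulk index} if $\varepsilon N\le n\le(1-\varepsilon)N$. The density of states at $\lambda_n$ is
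\[
\rho_n=\sqrt N\,\varrho(E_n),\qquad\text{where}\quad \varrho(E)=\frac{\sqrt{4-E^2}}{2\pi},\quad \int_{-2}^{E_n}\varrho=\frac nN .
\]
In the bulk, $\rho_n\asymp\sqrt N$.

\subsection{The variance of Chern numbers}
On the basis of a scaling argument and of simulations, Walker and Wilkinson \cite{WW} predicted that $\Var \mathrm{Ch}_n$ is asymptotic to a universal multiple of $|M|\rho_n^2$. Gat and Wilkinson \cite{GW} related the constant to a scaling function for the correlations of the curvature, which they computed numerically. To our knowledge, not even the order of growth in $N$ has been established rigorously. Our first result proves the prediction.

\begin{theorem}\label{th1}
There exist absolute constants $\gamma_k=\gamma_{-k}$, $k\in\Z$, with $\gamma_0>|\gamma_1|$, such that the following holds for all $M$ and $\kappa$ as in Section \ref{sec_ass}. For each $k$, as $N\to\infty$ and uniformly over bulk indices $n$,
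\begin{equation}\label{eq_main}
\Cov[G_n,G_{n+k}]=\big(\gamma_k+o(1)\big)\,|M|\,\rho_n^2 .
\end{equation}
In particular, $\Var \mathrm{Ch}_n\sim 2(\gamma_0-\gamma_1)\,|M|\,\rho_n^2$, which is of order $N$.
\end{theorem}

No averaging over $n$ is involved. The constants can be described in terms of the eigenvalues of one GUE matrix. For instance,
\begin{equation}\label{eq_var}
\gamma_0=\lim_{N\to\infty}\frac1{\pi\rho_n^2}\,\inf_f\,\E\bigg|\sum_{j\le n<k}\frac{d\lambda_j}{\lambda_k-\lambda_j}-df\bigg|^2,
\end{equation}
where $f$ ranges over the symmetric polynomials in $\lambda_1,\dots,\lambda_N$, and $|\cdot|$ is the Euclidean norm on $\R^N$.

\subsection{Correlations between gaps}
The picture proposed in \cite{WW} includes the hypothesis that different gaps have uncorrelated Chern numbers, which would mean that $\gamma_k=0$ for $k\ne0$. The simulations of Swartzberg, Wilkinson and Gat \cite{SWG} indicated instead a weak correlation that decays slowly. Our second result confirms this and identifies the rate.

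\begin{theorem}\label{th2}
There exist constants $c,C>0$ such that:
\begin{itemize}
\item[(i)] $\sum_{l,m}t_lt_m\gamma_{l-m}\ge c\sum_l t_l^2$ for every finitely supported real sequence $(t_l)$;
\item[(ii)] for every integer $K\ge2$,
\[
c\log K\le\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)\gamma_k\le C\log K .
\]
\end{itemize}
\end{theorem}

Thus $\gamma_k>0$ for infinitely many $k$, and $\gamma_k$ behaves like $1/|k|$ on average. Equivalently, the sum of $K$ consecutive gap Chern numbers has limiting variance of order $K\log K$ in units of $|M|\rho_n^2$, and not of order $K$.

\subsection{Application to charged level crossings}
Suppose that $H$ is defined on a compact oriented three-dimensional manifold $\Omega$ with boundary, and that its kernel satisfies the assumptions of Section \ref{sec_ass}. The equation $\lambda_n=\lambda_{n+1}$ then has finitely many solutions, known as Weyl points or diabolical points. Each solution $p$ has a \emph{charge} $\operatorname{ch}(p)$, defined as the Chern number of $\Pi_n$ on a small sphere around $p$.

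\begin{coro}\label{coro_weyl}
As $N\to\infty$, uniformly over bulk indices $n$,
\[
\Var\Big[\sum_{p\in\Omega:\ \lambda_n(p)=\lambda_{n+1}(p)}\operatorname{ch}(p)\Big]\sim\gamma_0\,|\partial\Omega|\,\rho_n^2 .
\]
\end{coro}

According to \cite{WA}, the number of these points is of order $\rho_n^3$ times the volume of $\Omega$. The corollary therefore says that their charges are hyperuniform, a screening effect discussed in \cite{WW,W04}.

\subsection{Methods and related literature}
Our starting point is the work of Feldheim, Haimi, Koliander and Romero \cite{FHKR} on Gaussian Weyl-Heisenberg functions, and we combine two of its ideas. The first is to write a topological charge as the integral of an explicit singular form, and to control that form by negative moments. The second is to expand a counting statistic into Wiener chaoses, in variables adapted to the symmetry of the model, and to evaluate the components with Feynman diagrams. Here the form is the Berry curvature and the symmetry is unitary conjugation.

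In \cite{FHKR} a single chaos of low order yields the right lower bound. In our problem each fixed order is negligible, because the variance sits at orders comparable to $N$. We therefore need all the components at once. The main observation is that the Berry curvature is divergence-free for the Gaussian measure. As a result, the diagrams collapse, and each component factors into a weight that depends only on $(M,\kappa)$ and a term that depends only on the GUE eigenvalues (Theorem \ref{th_chaos}). The sum over all orders is then asymptotic to a negative Sobolev norm of an explicit $2$-form on the Weyl chamber.

This norm is defined by a Witten Laplacian, as in Helffer and Sj\"ostrand \cite{HS}. The associated long-range random walk is familiar from the work of Erd\H{o}s and Yau on gaps \cite{EY} and from the eigenvector moment flow of Bourgade and Yau \cite{BY}; an antisymmetric version appears in Benigni \cite{Ben}. To pass to the limit, we couple two Dyson Brownian motions. Bulk limits of this dynamics near a fixed energy are known \cite{KO}. We need a version at a fixed index, and prove it directly. The one deep input from random matrix theory is the convergence of gaps at a fixed index \cite{EY,Tao}.

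We do not evaluate the constants $\gamma_k$ in closed form, and we do not address the asymptotic normality observed in \cite{SWG}.

\subsection{Organization}
Section \ref{sec_pre} collects facts about GUE eigenvalues and polynomial forms. Section \ref{sec_chaos} derives the chaos expansion, and Section \ref{sec_est} contains the upper bounds. Section \ref{sec_lim} proves \eqref{eq_main} and \eqref{eq_var}. Section \ref{sec_low} proves Theorem \ref{th2}, whose first part gives $\gamma_0>|\gamma_1|$. Corollary \ref{coro_weyl} and three auxiliary lemmas are proved in Section \ref{sec_aux}.

\section{Preliminaries on GUE Eigenvalues}\label{sec_pre}

\subsection{Notation}
We equip $\HH$ with the inner product $\tr(AB)$ and with the standard Gaussian measure $\nu$. Under $\nu$, the eigenvalues have law $\mu=Z^{-1}e^{-V}d\lambda$ on the chamber $\cW=\{\lambda_1<\dots<\lambda_N\}$, where
\[
V=\tfrac12|\lambda|^2-2\sum_{j<k}\log s_{jk},\qquad s_{jk}=|\lambda_k-\lambda_j| .
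\]
We write
\[
b_j=-\partial_jV=\sum_{k\ne j}\frac2{\lambda_j-\lambda_k}-\lambda_j .
\]
The norm of $L^p$ is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. Constants may depend on $\varepsilon$ and on the exponents involved, and estimates for bulk indices are meant for large $N$. Since $\varepsilon$ is arbitrary, such estimates also apply to indices at distance $o(N)$ from the bulk.

\subsection{Gaps}
We use the following known result.

\begin{theorem}\label{th_gaps}
Fix $K$. As $N\to\infty$ along any sequence of bulk indices $n$, the vector $(\rho_n s_{n+j,n+j+1})_{-K\le j<K}$ converges in law to a probability measure on $(0,\infty)^{2K}$ that depends only on $K$.
\end{theorem}

Indeed, by \cite[Theorem 2.2]{EY} this law is asymptotically independent of $n$, and its average over $n$ converges to the law of consecutive gaps of the sine process by the classical sine kernel asymptotics \cite{AGZ}. For a single gap see also \cite{Tao}. In Section \ref{sec_aux} we deduce the following moment bounds.

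\begin{lemma}\label{lem_mom}
Let $j<k$, and suppose that $[j,k]$ contains a bulk index. Then
\[
\|s_{jk}\|_p\asymp\frac{k-j}{\sqrt N}\quad(1\le p<\infty),\qquad
\|s_{jk}^{-1}\|_p\asymp\frac{\sqrt N}{k-j}\quad(1\le p<3).
\]
If $k-j\ge2$, the second estimate holds for $1\le p<5$.
\end{lemma}

For arbitrary $N$, $j$ and $k$, it is clear from the density that $s_{jk}^{-1}\in L^p(\mu)$ for $p<3$.

\subsection{Polynomial forms on the chamber}
Let $\cP^\ell$ be the space of differential $\ell$-forms on $\R^N$ that have polynomial coefficients and are invariant under permutations of the coordinates. We restrict them to $\cW$ and use the inner product $\langle\cdot,\cdot\rangle$ of $L^2(\mu)$. They are dense among all square-integrable forms on $\cW$: extend such a form by symmetry, approximate it by polynomials, and symmetrize. We identify a $2$-form $\phi=\sum_{j<k}\phi_{jk}\,d\lambda_j\wedge d\lambda_k$ with the antisymmetric array $(\phi_{jk})$, and put $|\phi|^2=\sum_{j<k}\phi_{jk}^2$.

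The density of $\mu$ vanishes on $\partial\cW$, so integration by parts produces no boundary terms. The adjoint of $d$ is
\[
\delta=-\sum_j\iota_j(\partial_j+b_j)=\sum_j\lambda_j\iota_j-\sum_j\iota_j\partial_j-2\sum_{j<k}\frac{\iota_j-\iota_k}{\lambda_j-\lambda_k},
\]
where $\iota_j$ is contraction with the $j$th coordinate vector. If $\phi$ is invariant, the coefficients of $(\iota_j-\iota_k)\phi$ vanish on $\{\lambda_j=\lambda_k\}$. Hence $\delta$ maps $\cP^\ell$ into $\cP^{\ell-1}$. Let $\Delta=d\delta+\delta d$.

The \emph{total degree} of a form is the degree of its coefficients plus $\ell$. Let $\cP^\ell_q$ consist of the elements of $\cP^\ell$ that have total degree at most $q$ and are orthogonal to those of total degree less than $q$. By Cartan's formula, $\Delta$ is the Lie derivative along $\sum_j\lambda_j\partial_j$ plus an operator that lowers the total degree. Since $\Delta$ is symmetric, it follows that
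\[
\Delta\phi=q\phi,\qquad\phi\in\cP^\ell_q .
\]
The operators $d$ and $\delta$ commute with $\Delta$, so they map $\cP_q^\ell$ into $\cP_q^{\ell\pm1}$. Note also that $\cP^2_q=\{0\}$ for $q\le2$, because a constant invariant $2$-form vanishes.

The Hessian of $V$ is the quadratic form $|v|^2+2\sum_{a<b}(v_a-v_b)^2/s_{ab}^2$. Therefore the Weitzenb\"ock formula $\Delta=-\sum_j(\partial_j^2+b_j\partial_j)+\operatorname{Hess}V$ gives, for $v\in\cP^1$ and $\phi\in\cP^2$,
\begin{align}
\langle v,\Delta v\rangle&=\E\Big[|\nabla v|^2+|v|^2+2\sum_{a<b}\frac{(v_a-v_b)^2}{s_{ab}^2}\Big],\label{eq_W1}\\
\langle\phi,\Delta\phi\rangle&=\E\big[|\nabla\phi|^2+2|\phi|^2+2D(\phi)\big],\qquad D(\phi)=\sum_k\sum_{a<b}\frac{(\phi_{ak}-\phi_{bk})^2}{s_{ab}^2}.\label{eq_W2}
\end{align}
Keeping only the terms with $k=b$, we obtain
\begin{equation}\label{eq_Dlow}
D(\phi)\ge\sum_{j<k}\phi_{jk}^2/s_{jk}^2 .
\end{equation}

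Let $\xi$ be an $\ell$-form with coefficients in $L^p(\mu)$ for some $p>1$. We denote by $\xi^{(q)}$ the element of the finite-dimensional space $\cP^\ell_q$ that has the same pairings with $\cP^\ell_q$ as $\xi$. For $2$-forms we define
\[
\langle\xi,\xi'\rangle_{-1}=\sum_q\frac{\langle\xi^{(q)},\xi'^{(q)}\rangle}{q},
\]
so that
\begin{equation}\label{eq_dual}
\|\xi\|_{-1}=\sup\big\{\langle\xi,\phi\rangle:\ \phi\in\cP^2,\ \langle\phi,\Delta\phi\rangle\le1\big\}.
\end{equation}

\subsection{The basic forms}
For $j<k$ let
\[
\eta^{jk}=\frac{d\lambda_j\wedge d\lambda_k}{s_{jk}^2},\qquad \zeta^{jk}=\frac{d\lambda_j}{s_{jk}},\qquad \eta_n=\sum_{j\le n<k}\eta^{jk}.
\]
The form $\eta^{jk}$ belongs to $L^p$ for $p<3/2$, but $\eta_n$ is not in $L^2$. Nevertheless, \eqref{eq_W2}, \eqref{eq_Dlow} and \eqref{eq_dual} show that
\begin{equation}\label{eq_single}
\|\eta^{jk}\|_{-1}\le\|s_{jk}^{-1}\|<\infty .
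\end{equation}

We have $\zeta^{jk}\in L^2$ and $d\zeta^{jk}=\eta^{jk}$. Since $e^{-V}/s_{jk}$ still vanishes on $\partial\cW$, we get $\langle\eta^{jk},\phi\rangle=\langle\zeta^{jk},\delta\phi\rangle$ for $\phi\in\cP^2$. Thus, if $\zeta$ is a linear combination of the forms $\zeta^{jk}$, then
\begin{equation}\label{eq_prim}
(d\zeta)^{(q)}=d\zeta^{(q)},\qquad\|d\zeta\|_{-1}^2=\cQ(\zeta),
\end{equation}
where, for any $1$-form $\zeta\in L^2$,
\begin{equation}\label{eq_Q}
\cQ(\zeta):=\sum_{q\ge1}\frac{\|d\zeta^{(q)}\|^2}q=\|\zeta\|^2-\sum_{q\ge1}\frac{\|\delta\zeta^{(q)}\|^2}q .
\end{equation}
The last equality follows from
\begin{equation}\label{eq_hodge}
\|d\zeta^{(q)}\|^2+\|\delta\zeta^{(q)}\|^2=q\|\zeta^{(q)}\|^2 .
\end{equation}
The orthogonal projection of $\zeta^{(q)}$ onto $d\cP^0$ is $q^{-1}d\delta\zeta^{(q)}$. Hence $\cQ(\zeta)^{1/2}$ is the $L^2$ distance from $\zeta$ to $d\cP^0$.

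\section{Chaos Expansion of Chern Numbers}\label{sec_chaos}

\subsection{From the chamber to matrices}
At a matrix with simple spectrum, write tangent vectors $X,Y\in\HH$ in an orthonormal eigenbasis and set
\[
\theta_{jk}(X,Y)=i\,(X_{jk}Y_{kj}-Y_{jk}X_{kj}).
\]
This does not depend on the phases of the eigenvectors. In the orthonormal real coordinates given by $X_{jk}=(u+iv)/\sqrt2$, we have $\theta_{jk}=du\wedge dv$. So the $\theta_{jk}$ with $j<k$ are orthonormal. To a $2$-form $\phi$ on $\cW$ we associate the $2$-form
\[
\widehat\phi=\sum_{j<k}\phi_{jk}(\lambda)\,\theta_{jk}
\]
on $\HH$. The map $\phi\mapsto\widehat\phi$ is an isometry from $L^p(\mu)$ into $L^p(\nu)$.

For a $2$-form $\beta$ on $\HH$ let $I(\beta)=\int_MH^*\beta$. As $dH(x)$ is independent of $H(x)$, we have $I(\beta)\in L^p$ whenever $\beta\in L^p(\nu)$ and $p\ge1$. Let $P_j$ be the $j$th eigenprojection. First order perturbation theory gives
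\[
d\Pi_n=\sum_{j\le n<k}\frac{P_j\,dH\,P_k+P_k\,dH\,P_j}{\lambda_j-\lambda_k},
\]
and \eqref{eq_G} becomes
\begin{equation}\label{eq_GI}
2\pi G_n=I(\widehat\eta_n).
\end{equation}

Let $(h_a)$ be orthonormal coordinates on $\HH$. We write $\beta(X,Y)=\sum_{a,b}\beta_{ab}X_aY_b$ with $\beta_{ab}=-\beta_{ba}$, so that $|\beta|^2=\frac12\sum_{a,b}\beta_{ab}^2$.

\begin{lemma}\label{lem_lift}
\begin{itemize}
\item[(i)] For every polynomial $2$-form $\beta$ on $\HH$ there is $\check\beta\in\cP^2$, with coefficients of degree at most that of the coefficients of $\beta$, such that $\langle\widehat\phi,\beta\rangle_{\nu}=\langle\phi,\check\beta\rangle$ for all $\phi\in L^p(\mu)$, $p>1$.
\item[(ii)] If $\phi\in\cP^2_q$, then the coefficients of $\widehat\phi$ belong to the Hermite chaos of order $q-2$, and
\begin{equation}\label{eq_divfree}
\sum_a(\partial_a-h_a)\widehat\phi_{ab}=0\qquad\text{for all }b .
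\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Both $\widehat\phi$ and $\nu$ are invariant under unitary conjugation, so we may replace $\beta$ by its average $\bar\beta$ over the unitary group. Let $\check\beta_{jk}(\lambda)$ be the inner product of $\bar\beta(\operatorname{diag}\lambda)$ with $\theta_{jk}$, the latter taken in the standard basis. This is a polynomial of the required degree. The form $\check\beta$ is invariant because permutation matrices are unitary.

(ii) By Solomon's theorem \cite{Sol}, $\cP^2$ is generated over the symmetric polynomials by wedge products of the differentials of two power sums. Thus $\phi$ is a sum of forms with coefficients $f(\lambda)(\lambda_j^l\lambda_k^m-\lambda_j^m\lambda_k^l)$, where $f$ is symmetric and $\deg f+l+m\le q-2$. Such a form lifts to
\begin{equation}\label{eq_poly}
(X,Y)\mapsto i\,f(\lambda(H))\,\tr\big(H^lXH^mY-H^mXH^lY\big),
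\end{equation}
which is a polynomial in $H$ of degree at most $q-2$. By (i), $\widehat\phi$ is orthogonal to all forms with polynomial coefficients of lower degree. This proves the first claim.

The form \eqref{eq_poly} changes sign under the isometry $H\mapsto H^{T}$. Hence the left-hand side of \eqref{eq_divfree} is a vector field on $\HH$ that is invariant under conjugation and odd under transposition. Its value at a diagonal matrix commutes with all diagonal unitaries, so it is diagonal. Transposition fixes both the point and the value, which must therefore be zero. By invariance, the field vanishes everywhere.
\end{proof}

\subsection{Diagrams}
In oriented charts write $\kappa_i=\partial_{x_i}\kappa$, $\kappa_{\bar j}=\partial_{y_j}\kappa$ and $\kappa_{i\bar j}=\partial_{x_i}\partial_{y_j}\kappa$. The expression $\det(\kappa_{i\bar j})\,dx\,dy$ does not depend on the charts. Define
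\begin{equation}\label{eq_w}
w_q=\frac{2q}{q-2}\int_M\int_M\kappa^{q-2}\det(\kappa_{i\bar j})\,dx\,dy,\qquad q\ge3 .
\end{equation}
In $g$-normal coordinates, at distance $t$ from the diagonal, $\kappa=1-t^2/2+O(t^3)$ and $\det(\kappa_{i\bar j})=1+O(t)$. Away from the diagonal, $|\kappa|<1$. Laplace's method gives
\begin{equation}\label{eq_wlim}
\lim_{q\to\infty}q\,w_q=4\pi|M| .
\end{equation}

\begin{prop}\label{prop_diag}
Let $\phi,\psi\in\cP^2_q$. Then $I(\widehat\phi)$ belongs to the $q$th Wiener chaos of the field $H$, and
\[
\E\big[I(\widehat\phi)I(\widehat\psi)\big]=w_q\langle\phi,\psi\rangle .
\]
\end{prop}

\begin{proof}
Put $\beta=\widehat\phi$, $\beta'=\widehat\psi$ and $r=q-2\ge1$. The density of $H^*\beta$ is
\[
\sum_{a\ne b}\beta_{ab}(H(x))\,\partial_1H_a(x)\,\partial_2H_b(x).
\]
The three factors in each term are independent, so the density is a Wick polynomial of order $q$. We compute its covariance with the density of $H^*\beta'$ at $y$ by the diagram formula \cite[Theorem 3.12]{Jan}. Each of the two vertices has $r$ plain legs and two differentiated legs. We sort the diagrams by the number of differentiated legs at $x$ that are joined to plain legs at $y$.

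If this number is zero, the contribution is
\[
\kappa^r\det(\kappa_{i\bar j})\sum_{a,b}\E[\beta_{ab}\beta'_{ab}]=2\kappa^r\det(\kappa_{i\bar j})\langle\phi,\psi\rangle .
\]
If it is two, the antisymmetric indices of $\beta_{ab}$ are contracted with $\partial_a\partial_b$, and the contribution vanishes. If it is one, the contribution is $\kappa^{r-1}\Theta S$, where
\begin{align*}
\Theta&=\kappa_1\kappa_{\bar1}\kappa_{2\bar2}+\kappa_2\kappa_{\bar2}\kappa_{1\bar1}-\kappa_1\kappa_{\bar2}\kappa_{2\bar1}-\kappa_2\kappa_{\bar1}\kappa_{1\bar2},\\
S&=\sum_{a,a',b}\E\big[\partial_{a'}\beta_{ab}\,\partial_a\beta'_{a'b}\big].
\end{align*}
For polynomial vector fields $u,v$ on $\HH$, Gaussian integration by parts gives
\[
\E\Big[\sum_a(\partial_a-h_a)u_a\cdot\sum_{a}(\partial_{a}-h_{a})v_{a}\Big]=\E[u\cdot v]+\sum_{a,a'}\E[\partial_{a'}u_a\,\partial_av_{a'}].
\]
We apply this to $u_a=\beta_{ab}$ and $v_a=\beta'_{ab}$ and sum over $b$. By \eqref{eq_divfree}, $S=-2\langle\phi,\psi\rangle$. The covariance of the two densities is therefore
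\[
2\langle\phi,\psi\rangle\big(\kappa^r\det(\kappa_{i\bar j})-\kappa^{r-1}\Theta\big).
\]
Finally, the exterior derivative in $y$ of $\sum_j\kappa^r(\kappa_1\kappa_{2\bar j}-\kappa_2\kappa_{1\bar j})\,dy_j$ has density $r\kappa^{r-1}\Theta+2\kappa^r\det(\kappa_{i\bar j})$. By Stokes' theorem,
\[
\iint\kappa^{r-1}\Theta=-\frac2r\iint\kappa^r\det(\kappa_{i\bar j}),
\]
which yields \eqref{eq_w}.
\end{proof}

\subsection{The expansion}
\begin{theorem}\label{th_chaos}
For all $N$ and $1\le n,m<N$, the variable $G_n$ is centered and square-integrable, its $q$th chaos component is $(2\pi)^{-1}I\big(\widehat{\eta_n^{(q)}}\big)$, and
\begin{equation}\label{eq_exact}
\Cov[G_n,G_m]=\frac1{4\pi^2}\sum_{q\ge3}w_q\,\big\langle\eta_n^{(q)},\eta_m^{(q)}\big\rangle .
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{prop_diag}, \eqref{eq_wlim} and \eqref{eq_single}, the orthogonal series $Y=\sum_qI\big(\widehat{\eta_n^{(q)}}\big)$ converges in $L^2$. By \eqref{eq_GI}, it suffices to show that $Y=I(\widehat\eta_n)$. Both variables belong to $L^{5/4}$.

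Let $F$ be a polynomial in finitely many values of the field. By Gaussian regression, the conditional expectation of $F\,\partial_1H_a(x)\,\partial_2H_b(x)$ given $H(x)$ is a polynomial in $H(x)$, of bounded degree and with coefficients that are continuous in $x$. Integrating over $M$, we find a polynomial form $\beta_F$ such that $\E[F\,I(\beta)]=\langle\beta,\beta_F\rangle_\nu$ for all $\beta\in L^{5/4}(\nu)$. By Lemma \ref{lem_lift}(i),
\[
\E[F\,I(\widehat\eta_n)]=\langle\eta_n,\check\beta_F\rangle=\sum_q\langle\eta_n^{(q)},\check\beta_F\rangle=\E[FY],
\]
where the sum is finite. Such polynomials $F$ are dense in $L^5$ \cite[Chapter 2]{Jan}, and the claim follows.
\end{proof}

\section{Covariance Estimates}\label{sec_est}

\subsection{Distant levels}
Summing \eqref{eq_single} over all pairs is too wasteful. We improve on it with a Poincar\'e inequality that uses the antisymmetry of $2$-forms.

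\begin{lemma}\label{lem_poinc}
For every antisymmetric array $\phi$ and every set $J$ of indices,
\[
\sum_{j<k\in J}\phi_{jk}^2\le\frac1{|J|}\sum_{k\in J}\ \sum_{a<b\in J}(\phi_{ak}-\phi_{bk})^2 .
\]
\end{lemma}

\begin{proof}
Restrict $\phi$ to $J\times J$. Let $P$ be the orthogonal projection onto the constant vectors and let $P'=1-P$. By antisymmetry $P\phi P=0$. In the Hilbert--Schmidt norm, therefore,
\[
\|P\phi\|=\|P\phi P'\|\le\|\phi P'\|=\|P'\phi\| .
\]
Hence $\frac12\|\phi\|^2\le\|P'\phi\|^2$, which is the assertion.
\end{proof}

Let $\eta_{n,R}$ and $\zeta_{n,R}$ be the sums of $\eta^{jk}$ and of $\zeta^{jk}$ over the pairs $j\le n<k$ with $k-j\le R$.

\begin{prop}\label{prop_tail}
For bulk indices $n$ and $R=1,2,4,\dots$,
\[
\|\eta_n\|_{-1}\le C\sqrt N,\qquad\|\eta_n-\eta_{n,R}\|_{-1}\le C\sqrt{N/R}.
\]
\end{prop}

\begin{proof}
By \eqref{eq_single} and Lemma \ref{lem_mom}, $\|\eta_{n,1}\|_{-1}\le C\sqrt N$. Let $r$ be a power of two, and suppose that $\xi=\eta_{n,2r}-\eta_{n,r}$ is not zero. It involves at most $2r^2$ pairs, all contained in $J=(n-2r,n+2r]\cap[1,N]$, and $|J|>r$. Let $L$ be the distance between the extreme eigenvalues with indices in $J$. By Lemma \ref{lem_poinc},
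\[
\sum_{j<k\in J}\phi_{jk}^2\le \frac{L^2}r\,D(\phi).
\]
The Cauchy--Schwarz inequality, \eqref{eq_W2} and \eqref{eq_dual} give $\|\xi\|_{-1}^2\le r^{-1}\E[L^2|\xi|^2]$. For each pair in $\xi$ we have $k-j>r\ge1$, so Lemma \ref{lem_mom} yields
\[
\E[L^2s_{jk}^{-4}]\le\|L\|_{18}^2\,\|s_{jk}^{-1}\|_{9/2}^4\le C\,\frac{r^2}N\cdot\frac{N^2}{r^4}.
\]
Hence $\|\xi\|_{-1}^2\le CN/r$. It remains to sum the norms over $r$.
\end{proof}

\subsection{Chaoses of low order}
\begin{lemma}\label{lem_lowmodes}
Let $j$ be a bulk index, let $f\in L^{5/2}(\mu)$ and let $\zeta=f\,d\lambda_j$. Then
\[
\sum_{q\le tN}\|\zeta^{(q)}\|^2\le C\sqrt t\,\|f\|_{5/2}^2,\qquad 0<t\le1 .
\]
\end{lemma}

\begin{proof}
We may assume that $t\ge1/N$. Put $K=\lceil t^{-1/2}\rceil$, and let $v\in\cP^1$ have total degree at most $tN$. Comparing $v_j$ with the average of $v_{j+1},\dots,v_{j+K}$, we get
\[
|v_j|\le\frac{|v|}{\sqrt K}+\frac{s_{j,j+K}}{\sqrt K}\Big(\sum_{a<b}\frac{(v_a-v_b)^2}{s_{ab}^2}\Big)^{1/2}.
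\]
By \eqref{eq_W1}, the last sum has expectation at most $tN\|v\|^2$. By Lemma \ref{lem_mom},
\[
\|fs_{j,j+K}\|\le\|f\|_{5/2}\|s_{j,j+K}\|_{10}\le CKN^{-1/2}\|f\|_{5/2}.
\]
Thus $|\langle\zeta,v\rangle|\le C(K^{-1/2}+\sqrt{Kt}\,)\|f\|_{5/2}\|v\|\le Ct^{1/4}\|f\|_{5/2}\|v\|$.
\end{proof}

We can now remove the surface from the problem.

\begin{coro}\label{coro_red}
As $N\to\infty$, uniformly over bulk indices $n$ and $m$,
\[
\Cov[G_n,G_m]=\frac{|M|}\pi\,\langle\eta_n,\eta_m\rangle_{-1}+o(N).
\]
\end{coro}

\begin{proof}
Fix $Q$ and $R$. By Proposition \ref{prop_tail}, \eqref{eq_prim}, \eqref{eq_hodge} and Lemma \ref{lem_lowmodes},
\[
\sum_{q\le Q}\frac{\|\eta_n^{(q)}\|^2}q\le\frac{CN}R+2\sum_{q\le Q}\|\zeta_{n,R}^{(q)}\|^2\le\frac{CN}R+C_R\,N\sqrt{Q/N}.
\]
As $R$ is arbitrary, the left-hand side is $o(N)$. By \eqref{eq_exact} and Proposition \ref{prop_tail}, the error in the statement is then at most
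\[
o(N)+CN\sup_{q>Q}\big|qw_q-4\pi|M|\big| .
\]
Let $Q\to\infty$ and use \eqref{eq_wlim}.
\end{proof}

\section{The Bulk Limit: Proof of Theorem \ref{th1}}\label{sec_lim}

In this section $n$ is a bulk index, $\rho=\rho_n$, and $x_j=\rho\lambda_{n+j}$. A \emph{local function} is a function of finitely many of the gaps $x_{j+1}-x_j$ that does not depend on $N$ or $n$. We say that a quantity \emph{has a bulk limit} if it converges to one and the same number along all sequences of bulk indices with $N\to\infty$. Such a limit does not depend on $\varepsilon$.

\subsection{Locality of Dyson Brownian motion}
The equation $d\lambda_j=\sqrt2\,dB_j+b_j\,ds$ has a unique strong solution, which stays in $\cW$ and is reversible with respect to $\mu$ \cite{Dy,RS}. We start it from $\mu$. If $f\in\cP^0_q$, then $e^{qs}f(\lambda(s))$ is a martingale by It\^o's formula. By density, the process $x_j(\tau)=\rho\lambda_{n+j}(\tau/\rho^2)$ satisfies
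\begin{equation}\label{eq_semi}
\E\big[u(x(0))\,u(x(\tau))\big]=\sum_qe^{-q\tau/\rho^2}\|u^{(q)}\|^2,\qquad u\in L^2(\mu).
\end{equation}
For any fixed $L\ge|j|$, the rescaled equation is $dx_j=\sqrt2\,dB_j+\tilde b_j\,d\tau$, with
\[
\tilde b_j=\frac{b_{n+j}}\rho=\sum_{|k|\le L,\,k\ne j}\frac2{x_j-x_k}+F_j,\qquad F_j=\sum_{|k|>L}\frac2{x_j-x_k}-\frac{x_j}{\rho^2}.
\]
We need two estimates. First,
\[
|F_j-F_0|\le|x_j-x_0|\Big(\rho^{-2}+\sum_{|k|>L}\frac2{|x_j-x_k|\,|x_0-x_k|}\Big).
\]
Lemma \ref{lem_mom} and H\"older's inequality, with exponents $18$, $9/2$ and $9/2$, give
\begin{equation}\label{eq_far}
\|F_j-F_0\|\le CK/L\qquad\text{if }|j|\le K\text{ and }L\ge2K+2 .
\end{equation}
Second, we use the time reversal argument of Lyons and Zheng \cite{LZ}. By reversibility, both variables $\pm(x_j(\tau)-x_j(0))-\int_0^\tau\tilde b_j$ are centered Gaussians of variance $2\tau$. Subtracting one from the other, we obtain
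\begin{equation}\label{eq_disp}
\|x_j(\tau)-x_j(0)\|_{10}\le C\sqrt\tau .
\end{equation}

\begin{prop}\label{prop_loc}
If $\Phi$ is a bounded Lipschitz local function and $\tau\ge0$, then $\E[\Phi(x(0))\Phi(x(\tau))]$ has a bulk limit.
\end{prop}

\begin{proof}
Consider two sequences of bulk indices, with processes $x$ and $x'$. It suffices to show that the difference of the two expectations tends to zero.

\smallskip\noindent\textbf{Step 1}. Suppose that $\Phi$ depends only on $x_{-J},\dots,x_J$, and let $\vartheta>0$. By Lemma \ref{lem_cut}, there is $\chi\colon\Z\to[0,1]$, equal to $1$ on $[-J,J]$ and supported in some interval $[-K,K]$, such that
\begin{equation}\label{eq_chi}
\sum_{j<k}\frac{(\chi_j-\chi_k)^2}{(j-k)^2}\le\vartheta .
\end{equation}
Fix $L\ge2K+2$ and put
\[
h_j(t)=\big(x_j(t)-x_0(0)\big)-\big(x'_j(t)-x'_0(0)\big),\qquad|j|\le L .
\]
By Theorem \ref{th_gaps}, we can couple the initial conditions so that $h_j(0)\to0$ in probability. By Lemma \ref{lem_mom}, the convergence also holds in $L^{10}$. We drive $x_j$ and $x_j'$ by the same Brownian motion $B_j$, where the $B_j$ are independent of the initial conditions. Let
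\[
y_j=h_j-\frac{\sum_k\chi_k^2h_k}{\sum_k\chi_k^2},\qquad U=\sum_j\chi_j^2y_j^2 .
\]
Then $\E U(0)\to0$. By \eqref{eq_disp}, far enough along the sequences, $\|y_j(t)\|_{10}\le C_\tau$ for $t\le\tau$ and $|j|\le L$. The constant $C_\tau$ does not depend on $K$ or $L$.

\smallskip\noindent\textbf{Step 2}. The noise cancels in $h_j$, and
\[
\dot h_j=\sum_{|k|\le L,\,k\neq j}a_{jk}(y_k-y_j)+F_j-F_j',\qquad a_{jk}=\frac2{(x_j-x_k)(x_j'-x_k')}>0 .
\]
We use $\sum_j\chi_j^2y_j=0$ and the identity
\[
(\chi_j^2y_j-\chi_k^2y_k)(y_j-y_k)=(\chi_jy_j-\chi_ky_k)^2-(\chi_j-\chi_k)^2y_jy_k
\]
to obtain
\[
\tfrac12\dot U\le\sum_{-L\le j<k\le L}a_{jk}(\chi_j-\chi_k)^2|y_jy_k|+\sum_j\chi_j^2|y_j|\big(|F_j-F_0|+|F'_j-F'_0|\big).
\]
Each process is stationary. Lemma \ref{lem_mom} with $p=5/2$ therefore gives $\|a_{jk}\|_{5/4}\le C(j-k)^{-2}$ at all times. By H\"older's inequality, \eqref{eq_far} and \eqref{eq_chi},
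\[
\limsup\E U(\tau)\le C'_\tau\big(\vartheta+K^2/L\big).
\]

\smallskip\noindent\textbf{Step 3}. Within $[-J,J]$, the gaps of $x$ and $x'$ differ by at most $2\sqrt U$. The upper limit of the difference of the two expectations is thus at most $C_{\Phi,\tau}(\vartheta+K^2/L)^{1/2}$. This difference does not depend on the coupling. Let $L\to\infty$ and then $\vartheta\to0$.
\end{proof}

\subsection{Convergence of the quadratic form}
\begin{prop}\label{prop_conv}
Let $(z_j)$ be a finite family of continuous local functions that are bounded in $L^{5/2}(\mu)$ as $N\to\infty$. Let $\zeta=\sum_jz_j\,d\lambda_{n+j}$. Then $\cQ(\zeta)$ has a bulk limit.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1}. Since $\cQ^{1/2}$ is a seminorm bounded by the $L^2$ norm, we may modify $\zeta$ by forms whose $L^2$ norm is small uniformly for large $N$. First we assign the coefficient $-K^{-1}\sum_jz_j$ to $K$ new indices. This costs $O(K^{-1/2})$ and makes $\sum_jz_j=0$.

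Next we choose $J$ so that $z_j=0$ for $|j|>J$ and all $z_j$ depend only on the $2J+2$ gaps of $x_{-J-1},\dots,x_{J+1}$. We multiply all the $z_j$ by one cutoff function with compact support in $(0,\infty)^{2J+2}$, and then mollify them. The error can be made small by Theorem \ref{th_gaps} and the $L^{5/2}$ bound. We may therefore assume that
\[
z_j\in C_c^\infty\big((0,\infty)^{2J+2}\big),\qquad\sum_jz_j=0 .
\]
In particular, $\|\zeta\|^2$ has a bulk limit by Theorem \ref{th_gaps}.

\smallskip\noindent\textbf{Step 2}. Let
\[
u=\rho^{-1}\delta\zeta=-\sum_j(\partial_{x_j}z_j+\tilde b_jz_j),\qquad
\Phi_L=-\sum_j\Big(\partial_{x_j}z_j+z_j\sum_{|k|\le L,\,k\ne j}\frac2{x_j-x_k}\Big).
\]
On the support of $z_j$, the gaps adjacent to $x_j$ are bounded below. Hence $\Phi_L$ is a bounded Lipschitz local function. Since $\sum_jz_j=0$, we have $u-\Phi_L=-\sum_jz_j(F_j-F_0)$, whose $L^2$ norm is $O(1/L)$ by \eqref{eq_far}. Consequently $\|u\|$ is bounded. By Proposition \ref{prop_loc}, $\E[u(x(0))u(x(\tau))]$ has a bulk limit for every $\tau$.

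\smallskip\noindent\textbf{Step 3}. Integration by parts shows that $\delta\zeta^{(q)}=\rho\,u^{(q)}$ and $u^{(0)}=0$. By \eqref{eq_Q} and \eqref{eq_semi}, for $T\ge1$,
\[
\cQ(\zeta)=\|\zeta\|^2-\int_0^T\E\big[u(x(0))u(x(\tau))\big]\,d\tau-\sum_{q\ge1}e^{-qT/\rho^2}\frac{\|\delta\zeta^{(q)}\|^2}q .
\]
The integral has a bulk limit by dominated convergence. We split the last sum at $q=N/\sqrt T$. By \eqref{eq_hodge} and Lemma \ref{lem_lowmodes}, it is at most
\[
\sum_{q\le N/\sqrt T}\|\zeta^{(q)}\|^2+e^{-\sqrt TN/\rho^2}\|\zeta\|^2\le C_z\big(T^{-1/4}+e^{-\sqrt T}\big).
\]
This bound is uniform in $N$ and tends to zero as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{eq_main} and \eqref{eq_var}]
Fix $k$ and $R$. The coefficients of $\rho^{-1}(\zeta_{n,R}\pm\zeta_{n+k,R})$ are finite sums of local functions $\pm1/(x_l-x_j)$, which are bounded in $L^{5/2}$ by Lemma \ref{lem_mom}. By Proposition \ref{prop_conv}, \eqref{eq_prim} and polarization, $\rho^{-2}\langle\eta_{n,R},\eta_{n+k,R}\rangle_{-1}$ has a bulk limit. Proposition \ref{prop_tail} allows us to let $R\to\infty$. Hence the bulk limit
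\begin{equation}\label{eq_gamma}
\gamma_k:=\lim\frac{\langle\eta_n,\eta_{n+k}\rangle_{-1}}{\pi\rho_n^2}
\end{equation}
exists. It involves neither $M$ nor $\kappa$, and $\gamma_k=\gamma_{-k}$ because $\rho_{n+k}/\rho_n\to1$. Corollary \ref{coro_red} now gives \eqref{eq_main}. Formula \eqref{eq_var} follows from \eqref{eq_prim} and the description of $\cQ$ as a squared distance.
\end{proof}

\section{Non-Degeneracy and Slow Decay: Proof of Theorem \ref{th2}}\label{sec_low}

We take $n=\lfloor N/2\rfloor$ and $\varepsilon=1/4$, so that all constants are absolute. We count indices from $n$, writing $j$ for $n+j$. For a finitely supported sequence $(t_l)$, let $\xi=\sum_lt_l\eta_l$. By \eqref{eq_gamma},
\begin{equation}\label{eq_xi}
\xi_{jk}=\frac1{s_{jk}^2}\sum_{j\le l<k}t_l\quad(j<k),\qquad
\sum_{l,m}t_lt_m\gamma_{l-m}=\lim_{N\to\infty}\frac{\|\xi\|_{-1}^2}{\pi\rho_n^2}.
\end{equation}

\subsection{Lower bounds}
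We test $\xi$ against forms that are constant on the chamber. They are not permutation invariant polynomials, so this needs a justification.

\begin{lemma}\label{lem_test}
If $\phi$ has constant coefficients on $\cW$, then
\[
\langle\xi,\phi\rangle^2\le2\,\|\xi\|_{-1}^2\,\big(|\phi|^2+\E D(\phi)\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the bilinear form defined by the right-hand side of \eqref{eq_W2}. It is finite on $\phi$ because $s_{ab}^{-1}\in L^2$. Integration by parts gives $\mathcal E(\phi,\psi)=\langle\phi,\Delta\psi\rangle$ for $\psi\in\cP^2$. For $\psi=\sum_{q\le Q}\phi^{(q)}$, this means that $\mathcal E(\phi,\psi)=\mathcal E(\psi,\psi)$. Hence $\mathcal E(\psi,\psi)\le\mathcal E(\phi,\phi)$, and by \eqref{eq_dual},
\[
\langle\xi,\psi\rangle^2\le\|\xi\|_{-1}^2\,\mathcal E(\phi,\phi).
\]
As $Q\to\infty$, $\psi\to\phi$ in $L^2$. By \eqref{eq_Dlow}, $\psi_{jk}/s_{jk}$ stays bounded in $L^2$, so it converges weakly to $\phi_{jk}/s_{jk}$. Pairing with $s_{jk}^{-1}\in L^2$, we conclude that $\langle\xi,\psi\rangle\to\langle\xi,\phi\rangle$.
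\end{proof}

To prove part (i), let $\phi_{l,l+1}=-\phi_{l+1,l}=t_l$ and let all other coefficients vanish. By Lemma \ref{lem_mom},
\begin{align*}
\langle\xi,\phi\rangle&=\sum_lt_l^2\,\E s_{l,l+1}^{-2}\ge cN\sum_lt_l^2,\\
\E D(\phi)&\le2\sum_{a,k}\phi_{ak}^2\sum_{b\ne a}\E s_{ab}^{-2}\le CN\sum_lt_l^2 .
\end{align*}
Lemma \ref{lem_test} gives $\|\xi\|_{-1}^2\ge cN\sum_lt_l^2$, and (i) follows from \eqref{eq_xi}. The choices $(t_0,t_1)=(1,\pm1)$ give $\gamma_0>|\gamma_1|$, which completes the proof of Theorem \ref{th1}.

For part (ii), let $t_l=1$ for $0\le l<K$ and $t_l=0$ otherwise. We must show that $\|\xi\|_{-1}^2\asymp NK\log K$ for large $N$. By (i), we may assume for the lower bound that $K$ is large. Let
\[
\chi_j=\big(1-|2j/K-1|\big)_+,\qquad\phi_{jk}=\sgn(k-j)\,\chi_j\chi_k .
\]
For $0\le j<k\le K$ we have $\xi_{jk}=(k-j)s_{jk}^{-2}$. Thus
\[
\langle\xi,\phi\rangle\ge cN\sum_{K/4\le j<k\le3K/4}\frac1{k-j}\ge cNK\log K .
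\]
For $a<b$,
\[
|\phi_{ak}-\phi_{bk}|\le\chi_k\big(|\chi_a-\chi_b|+2\cdot\mathbf 1_{\{0\le a\le k\le b\le K\}}\big).
\]
Moreover, $\sum_{a<b}(\chi_a-\chi_b)^2(b-a)^{-2}\le C$, and for each $k$ the sum of $(b-a)^{-2}$ over the pairs $a<b$ in the indicator is at most $C\log K$. By Lemma \ref{lem_mom}, $\E D(\phi)\le CNK\log K$. Since $|\phi|^2\le K^2=o(N)$, Lemma \ref{lem_test} yields $\|\xi\|_{-1}^2\ge cNK\log K$.

\subsection{Upper bound}
We keep the same $\xi$ and let $R\in[K,2K)$ be a power of two. By Proposition \ref{prop_tail}, the pairs with $k-j>R$ contribute at most $CK\sqrt{N/R}\le C\sqrt{NK}$ to $\|\xi\|_{-1}$. By \eqref{eq_Dlow}, the pairs with $k-j=1$ contribute at most $(\sum_{0\le l<K}\E s_{l,l+1}^{-2})^{1/2}\le C\sqrt{NK}$.

Let $\xi'$ be the remaining part. For each power of two $r<R$, assign every pair in $\xi'$ with $r<k-j\le2r$ to an interval $J=[2ri,2ri+4r]$, $i\in\Z$, that contains it. Only $O(K/r)$ intervals are needed at scale $r$. Let $\xi^J$ be the part of $\xi'$ assigned to $J$, and let $S_J$ be the sum of the squares of the consecutive gaps in $J$.

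For $a<b$ in $J$ we have $s_{ab}^2\le(b-a)S_J$. Also, for fixed $a<b$, the sum of $(b-a)/|J|$ over all our intervals containing $a$ and $b$ is bounded by an absolute constant. Lemma \ref{lem_poinc} therefore gives
\[
\sum_J\frac1{S_J}\sum_{j<k\in J}\phi_{jk}^2\le C\,D(\phi).
\]
By the Cauchy--Schwarz inequality and \eqref{eq_dual},
\[
\|\xi'\|_{-1}^2\le C\sum_J\E\big[S_J|\xi^J|^2\big].
\]
At scale $r$, the form $\xi^J$ has $O(r^2)$ coefficients, each at most $2rs_{jk}^{-2}$. By Lemma \ref{lem_mom}, $\|S_J\|_9\le Cr/N$ and $\|s_{jk}^{-1}\|_{9/2}\le C\sqrt N/r$. Hence $\E[S_J|\xi^J|^2]\le CNr$. Each of the $O(\log K)$ scales contributes at most $CNK$, and Theorem \ref{th2} is proved. \qed

\section{Auxiliary Results and Postponed Proofs}\label{sec_aux}

\subsection{Degeneracies}
\begin{lemma}\label{lem_trans}
On a closed surface, almost surely $H(x)$ has simple spectrum for all $x$. On a compact three-dimensional manifold, almost surely $H(x)$ has a multiple eigenvalue at only finitely many points, none of them on the boundary.
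\end{lemma}

\begin{proof}
The Hermitian matrices with ordered multiplicities $m_1,m_2,\dots$ form a submanifold of codimension $\sum_i(m_i^2-1)$. For a matrix with a multiple eigenvalue this is at least $3$, with equality only if there is a single double eigenvalue.

Given $x_0$, write $H(x)=\kappa(x,x_0)H(x_0)+\widetilde H(x)$, where $\widetilde H$ is independent of $H(x_0)$. For $x$ near $x_0$, the map $(x,A)\mapsto\kappa(x,x_0)A+\widetilde H(x)$ is a submersion. By the parametric transversality theorem, $H$ is almost surely transverse to all these submanifolds near $x_0$, and by compactness everywhere. The same applies to the restriction of $H$ to the boundary. On a surface, there are thus no degenerate points. In dimension three they form a closed set of isolated points, which is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro_weyl}]
The form $\tr(\Pi_n\,d\Pi_n\wedge d\Pi_n)$ is smooth and closed outside the finite set $\{\lambda_n=\lambda_{n+1}\}$. By Stokes' theorem, the total charge equals the Chern number $G_n$ of the surface $\partial\Omega$. The restriction of $\kappa$ to this surface satisfies our assumptions, so Theorem \ref{th1} applies.
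\end{proof}

\subsection{Proof of Lemma \ref{lem_mom}}
Let $s=s_{jk}$. The function $e^{-V}s^{-2}$ is log-concave on $\cW$. If $j<l<k$, then $s_{jl}s_{lk}/s_{jk}$ is concave, so $e^{-V}s^{-4}$ is log-concave as well. By Pr\'ekopa's theorem \cite{Pre}, the density $f$ of $s$ is $s^a$ times a log-concave function. Here $a=2$, and we may take $a=4$ if $k-j\ge2$.

Let $f_0$ be the Gamma density with shape $a+1$ and the same mean as $f$. Then $f/f_0$ is log-concave. As the two densities have equal mass and equal mean, either $f=f_0$, or $f-f_0$ has the sign pattern $-,+,-$. It follows that $\int\Psi f\le\int\Psi f_0$ for convex $\Psi\ge0$, as one sees by subtracting from $\Psi$ the affine function that interpolates it at the two sign changes. Taking $\Psi(s)=s^{\pm p}$, and using Jensen's inequality for the opposite bounds, we get
\begin{equation}\label{eq_comp}
\|s\|_p\asymp\E s\quad(1\le p<\infty),\qquad\|s^{-1}\|_p\asymp1/\E s\quad(1\le p<a+1).
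\end{equation}

It remains to estimate $\E s$. For $\varepsilon N/2\le l\le(1-\varepsilon/2)N$, the variables $s_{l,l+1}/\E s_{l,l+1}$ are tight in $(0,\infty)$ by \eqref{eq_comp}, and so are the variables $\sqrt N\,s_{l,l+1}$ by Theorem \ref{th_gaps}. Hence $\E s_{l,l+1}\asymp N^{-1/2}$ in this range. Summing over $l$ proves the lemma when $k-j\le\varepsilon N/4$. Otherwise, $[j,k]$ contains at least $cN$ such gaps, while $\E s_{jk}\le\E s_{1N}\le C\sqrt N$. \qed

\subsection{A logarithmic cutoff}
\begin{lemma}\label{lem_cut}
For every $J\ge1$ and $\vartheta>0$, there is a finitely supported $\chi\colon\Z\to[0,1]$ that equals $1$ on $[-J,J]$ and satisfies \eqref{eq_chi}.
\end{lemma}

\begin{proof}
For $K>J$ let $\ell=\log(K/J)$, $\chi_0=1$, and $\chi_j=\min\{1,\ell^{-1}\log_+(K/|j|)\}$ for $j\neq0$. Since $\chi$ is even and $\chi_0=\chi_1$, the sum in \eqref{eq_chi} is bounded by a constant times its part over $1\le j<k$. That part is at most
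\[
\frac1{\ell^2}\sum_{1\le j<K}\ \sum_{k>j}\frac{\log^2(k/j)}{(k-j)^2}\le\frac C{\ell^2}\sum_{1\le j<K}\frac1j\le\frac{C\log K}{\log^2(K/J)},
\]
which tends to zero as $K\to\infty$.
\end{proof}

\end{document}
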